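# Weak measure solutions of the planar Keller–Segel equation: uniqueness, sharp lifespan, and the mean-field limit up to blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fournier and Tardy constructed a global weak measure solution of the planar Keller–Segel equation for every initial measure of mass less than $8\pi$. We solve the Cauchy problem in their solution class for every finite mass. A solution exists if and only if all atoms of the initial measure are smaller than $8\pi$. It is then unique, with no integrability, entropy or moment assumption, and it cannot be continued past blow-up. The blow-up time is continuous for weak convergence of the data. Finally, for every mass, the particle system with the unregularised kernel converges to this solution, and its explosion time converges to the blow-up time.

## 1. Introduction

We study
$$\partial_t f+\nabla\cdot(f\,K*f)=\Delta f\quad\text{on }\mathbb R^2,\qquad K(x)=-\frac{x}{2\pi|x|^2},\quad K(0)=0 .$$
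Let $\mathcal M_M$ be the set of nonnegative measures of mass $M>0$. Weak convergence is tested against $C_b(\mathbb R^2)$ and is metrised by the bounded-Lipschitz distance $d$. Write $\operatorname{at}(\mu)=\max_x\mu(\{x\})$. For $\varphi\in C_b^2(\mathbb R^2)$ put
$$H_\varphi(x,y)=K(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y)),\qquad 
\mathcal L(\mu,\varphi)=\langle\mu,\Delta\varphi\rangle+\tfrac12\iint H_\varphi\,d\mu\,d\mu .$$
As in [FT], a **weak solution** on $I=[0,T)$ or $[0,T]$ is a curve $f\in C(I;\mathcal M_M)$ such that
$$\langle f_t-f_0,\varphi\rangle=\int_0^t\mathcal L(f_s,\varphi)\,ds\qquad(t\in I,\ \varphi\in C_b^2).$$

### Previous results

**Existence.** For $M<8\pi$, Fournier and Tardy [FT] construct a global weak solution with
$$\int_0^T\!\!\iint|x-y|^{\gamma-2}f_t(dx)f_t(dy)\,dt\le A_{M,\gamma}(1+T),\qquad \frac M{4\pi}<\gamma<2. \tag{1}$$

**Conditional uniqueness.** If $\operatorname{at}(f_0)<8\pi$, Bedrossian and Masmoudi [BM] prove local existence and uniqueness of *mild* solutions, which by definition satisfy $\sup_t t^{1/4}\|f_t\|_{4/3}<\infty$. By Wei [W], these are global exactly when $M\le8\pi$. Egaña Fernández and Mischler [EM] prove uniqueness of free-energy solutions.

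Whether more general solutions agree with the mild one is left open in [BM]. Tardy [T1] names uniqueness of weak solutions as the missing step in the mean-field limit, and writes that "it seems very difficult to prove that our weak solution is mild".

**Large atoms.** Senba and Suzuki [SS] prove instantaneous blow-up, for their weak solutions in bounded domains, when an atom is strictly larger than $8\pi$. Atoms in limits of smooth solutions are analysed in [CLW]. Continuations past blow-up, which obey different formulations at the atoms, are built in [DS, LSV].

**Particles.** For the singular particle system in the plane, convergence is known *along subsequences* for $M<2\pi$ [FJ] and for $M\le8\pi$ [T1]. Full convergence, with a rate, is known on the torus for regular subcritical data [BJW]; see also [CRS]. Convergence for supercritical mass is known for regularised kernels [ORT]. The singular supercritical system is constructed up to its explosion in [FT2, T2]. I know of no mean-field limit for it.

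### Results

**Theorem 1.** *Let $M>0$ and $f_0\in\mathcal M_M$.*

*(a) If $\operatorname{at}(f_0)\ge8\pi$, there is no weak solution starting from $f_0$ on any interval $[0,T)$ with $T>0$.*

*(b) If $\operatorname{at}(f_0)<8\pi$, there are $T^*\in(0,\infty]$ and a weak solution $f$ on $[0,T^*)$ starting from $f_0$ with the following property. Every weak solution on an interval $[0,T)$ starting from $f_0$ has $T\le T^*$ and coincides with $f$. Moreover, $f$ is smooth and positive for $0<t<T^*$, and $\sup_{0<t\le T}t\|f_t\|_\infty<\infty$ for each $T<T^*$.*

*(c) In case (b), $T^*=\infty$ if and only if $M\le8\pi$. If $M>8\pi$, then $f_t$ has a weak limit $f_{T^*}$ as $t\uparrow T^*$. This limit has full support, and $\operatorname{at}(f_{T^*})\ge8\pi$.*

*(d) If $M<8\pi$, then for all $t>0$ and all $\gamma\in(0,2)$,*
$$\|f_t\|_\infty\le \frac{C_M}t,\qquad \iint|x-y|^{\gamma-2}f_t(dx)f_t(dy)\le C_{M,\gamma}\,t^{\gamma/2-1}. \tag{2}$$

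Thus (1) holds for every weak solution of subcritical mass and every $\gamma\in(0,2)$, with right side $C\,T^{\gamma/2}$. The power of $T$ is optimal, and the estimate fails for $\gamma\le0$.

**Theorem 2.** *Let $f_0\in\mathcal M_M$ with $\operatorname{at}(f_0)<8\pi$, and let $f_0^n\to f_0$ weakly; the masses may vary. Then the corresponding solutions, which exist for large $n$, satisfy $T_n^*\to T^*$ in $(0,\infty]$. For every $T<\infty$,*
$$\sup_{t\le T}d\big(f^n_{t\wedge T_n^*},f_{t\wedge T^*}\big)\to0 .$$

The particle system is formally
$$dX^i_t=\sqrt2\,dB^i_t+\frac MN\sum_jK(X_t^i-X_t^j)\,dt,\qquad \mu^N_t=\frac MN\sum_{i=1}^N\delta_{X^i_t}.$$
Let $E_N\subset(\mathbb R^2)^N$ be the open set of configurations whose empirical measure, normalised in this way, has all atoms smaller than $8\pi$. Put
$$A_N\Psi=\Delta\Psi+\frac MN\sum_{i<j}K(x^i-x^j)\cdot(\nabla_i\Psi-\nabla_j\Psi).$$
By a **particle system** we mean a continuous adapted process $X$ in $(\mathbb R^2)^N$, stopped at its exit time $\zeta_N$ from $E_N$ (the explosion time), with two properties.

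- **(P1)** Almost surely, the particles are distinct for almost every $t<\zeta_N$.
- **(P2)** For every permutation-invariant $\Psi\in C_c^\infty(E_N)$, the process $\Psi(X_t)-\int_0^{t\wedge\zeta_N}A_N\Psi(X_s)\,ds$ is a martingale.

In Section 7 we check that the process of [T2] has these properties, for every $M$ and all large $N$.

**Theorem 3.** *Let $M>0$ and $f_0\in\mathcal M_M$ with $\operatorname{at}(f_0)<8\pi$. Consider particle systems with $\mu_0^N\to f_0$ in probability. Then $\zeta_N\to T^*$ in probability in $[0,\infty]$, and for every $T<\infty$,*
$$\sup_{t\le T}d\big(\mu^N_{t\wedge\zeta_N},f_{t\wedge T^*}\big)\to0\quad\text{in probability}.$$
*In particular, if $M>8\pi$, then $\mu^N_{\zeta_N}\to f_{T^*}$ in probability.*

**What is new.** To my knowledge, the following are new:

- the unconditional uniqueness and the maximality in Theorem 1(b);
- Theorem 1(a), notably for an atom of mass exactly $8\pi$ on an arbitrary background;
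- Theorems 2 and 3.

The solution $f$ turns out to be the mild solution. For that solution, existence, the dichotomy in (c), and $1/t$ decay were already known. Theorem 3 gives no rate of convergence.

**Method and credit.** We use a relaxed formulation that is closed under weak limits, in the spirit of the defect measures of [P, SS]. Section 3 localises Wei's heat-kernel monotonicity formula [W] and shows that it needs no a priori regularity. Section 4 uses a two-point functional, as in [FT], and a localised virial argument, as in [SS, BZ]. To reach the mass $8\pi$ exactly, we let the virial weight shrink and move with the far field, so that all error terms are absorbed.

### The result we use from [BM]

Let $G_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$. A *mild solution* on $[0,T]$ is a weak-$*$ continuous curve of finite nonnegative measures with $\sup_{0<t<T}t^{1/4}\|f_t\|_{4/3}<\infty$ and
$$f_t=G_t*f_0-\int_0^t\nabla\cdot G_{t-s}*(f_s\,K*f_s)\,ds. \tag{3}$$

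**Theorem BM** ([BM], Theorems 1 and 2 of the arXiv version and the discussion between them). *If $\operatorname{at}(f_0)<8\pi$, there is a local mild solution starting from $f_0$, and any two such solutions agree for small times. Nonzero mild solutions are smooth and positive for $t>0$.*

Mild solutions are weak solutions. Indeed, the Hardy–Littlewood–Sobolev inequality gives $\|f_s\,(|K|*f_s)\|_1\le Cs^{-1/2}$. So (3) conserves mass, and it can be tested against $\varphi$ and symmetrised.

## 2. Relaxed solutions

For $x\ne y$ and $e=(x-y)/|x-y|$,
$$H_\varphi(x,y)=-\frac1{2\pi}\int_0^1\nabla^2\varphi\big(y+\theta(x-y)\big)(e,e)\,d\theta .$$
Let $H^\pm_\varphi=H_\varphi$ off the diagonal. Let $H^+_\varphi(x,x)$ and $H_\varphi^-(x,x)$ be the maximum and the minimum of $-\frac1{2\pi}\nabla^2\varphi(x)(e,e)$ over unit vectors $e$. These are the upper and lower limits of the off-diagonal values. Hence $H^+_\varphi$ is upper semicontinuous, $H^-_\varphi=-H^+_{-\varphi}$, and continuous off-diagonal bounds for $H_\varphi$ extend to $H^\pm_\varphi$.

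Define $\mathcal L^\pm$ like $\mathcal L$, with $H^\pm_\varphi$ in place of $H_\varphi$. Then $\mu\mapsto\mathcal L^+(\mu,\varphi)$ is weakly upper semicontinuous, and
$$|\mathcal L^\pm(\mu,\varphi)-\mathcal L^\pm(\mu,\tilde\varphi)|\le \Big(2M+\frac{M^2}{4\pi}\Big)\|\nabla^2(\varphi-\tilde\varphi)\|_\infty . \tag{4}$$
The same bound holds for $\mathcal L$.

A curve $f\in C(I;\mathcal M_M)$ is a **relaxed solution** if
$$\langle f_t-f_s,\varphi\rangle\le\int_s^t\mathcal L^+(f_u,\varphi)\,du\qquad(s\le t\text{ in } I,\ \varphi\in C_b^2). \tag{5}$$
By truncation, mollification and dominated convergence, it suffices to check (5) for $\varphi\in C_c^\infty$. Replacing $\varphi$ by $-\varphi$ gives the reverse inequality with $\mathcal L^-$.

Both weak and relaxed solutions are invariant under translations, time shifts and mass-preserving parabolic scaling. Both satisfy
$$|\langle f_t-f_s,\varphi\rangle|\le C_M\|\nabla^2\varphi\|_\infty|t-s| . \tag{6}$$

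**Lemma 4.** *A weak solution has no atoms for almost every time. In particular, it is a relaxed solution.*

*Proof.* Let $e_R(x)=R^2e^{-|x|^2/R^2}$ and $J(t)=\langle f_t,e_R*f_t\rangle\in[0,R^2M^2]$. We have
$$J(t)-J(s)=\langle f_t-f_s,\,e_R*(f_t+f_s)\rangle .$$
By (6), $t\mapsto e_R*f_t$ is continuous into $C_b^2$. Sum over a partition of $[0,T]\subset I$ and refine it, using (4). This gives
$$J(T)-J(0)=2\int_0^T\mathcal L(f_t,e_R*f_t)\,dt .$$

Now let $R\to0$. We have $\|\nabla^2e_R*f_t\|_\infty\le CM$ and $\|\nabla e_R*f_t\|_\infty\le CMR$. So $H_{e_R*f_t}$ is bounded and tends to $0$ off the diagonal, and it is $0$ on the diagonal. Also $\Delta e_R$ is bounded and tends to $-4\cdot\mathbf 1_{\{0\}}$. Dominated convergence gives
$$\int_0^T\sum_xf_t(\{x\})^2\,dt=0 .$$
Finally, $\mathcal L=\mathcal L^\pm$ on measures without atoms. ∎

**Lemma 5.** *Let $f$ be a relaxed solution. Let $t\mapsto\varphi_t$ be continuous into $C_b^2$ and $C^1$ into $C_b$. Then $w(t)=\langle f_t,\varphi_t\rangle$ is locally Lipschitz, and almost everywhere*
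$$\mathcal L^-(f_t,\varphi_t)\le w'(t)-\langle f_t,\partial_t\varphi_t\rangle\le\mathcal L^+(f_t,\varphi_t).$$

*Proof.* On a partition, write
$$w(t_{k+1})-w(t_k)=\int_{t_k}^{t_{k+1}}\langle f_{t_{k+1}},\partial_u\varphi_u\rangle\,du+\langle f_{t_{k+1}}-f_{t_k},\varphi_{t_k}\rangle .$$
Bound the last term by (5) or its reverse, sum, and refine the partition using (4). This gives both inequalities in integrated form, with locally bounded integrands. ∎

We record two more facts. First, let $m_\rho(\mu)=\sup_x\mu(\bar B(x,\rho))$ for $\rho\ge0$. Then
$$\mu_n\to\mu\ \text{ and }\ \rho_n\to0\quad\Longrightarrow\quad\limsup_n m_{\rho_n}(\mu_n)\le\operatorname{at}(\mu). \tag{7}$$
Indeed, along a subsequence, nearly optimal centres either escape to infinity or converge. Use tightness in the first case and the portmanteau theorem in the second.

Second, let $\varphi(x)=\Phi(|x|^2)$, $p=-\Phi'$ and $q=\Phi''$. Write $p_x=p(|x|^2)$ and $q_x=q(|x|^2)$. Then $\nabla\varphi=-2xp_x$ and $\Delta\varphi=-4p_x+4|x|^2q_x$. For $x\neq y$,
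$$\pi H_\varphi(x,y)=\frac{(x-y)\cdot(xp_x-yp_y)}{|x-y|^2}
=\frac{p_x+p_y}2+\frac{(|x|^2-|y|^2)(p_x-p_y)}{2|x-y|^2}. \tag{8}$$

## 3. Smoothing below local mass $8\pi$

**Lemma 6.** *Let $f$ be a relaxed solution, let $r<t$ be in $I$, let $h>0$, and put $\tau(s)=t+h-s$. Let $\rho>0$ and $b$ be continuous functions on $[r,t]$ with $m_{\rho(s)}(f_s)\le b(s)$. Then*
$$\|G_h*f_t\|_\infty\le\frac{M}{4\pi\tau(r)}\exp\int_r^t\Big(\frac{b(s)}{8\pi\tau(s)}+\frac{M}{\pi\rho(s)\sqrt{\tau(s)}}\Big)ds .$$

*Proof.* For $\varphi=G_\tau$ we have $p_x=G_\tau(x)/4\tau$, which decreases in $|x|$. So the last term of (8) is nonpositive, and
$$H^+_{G_\tau}(x,y)\le\frac{G_\tau(x)+G_\tau(y)}{8\pi\tau}.$$
We use this for $|x-y|\le\rho$. For $|x-y|>\rho$ we use $|\nabla G_\tau|\le2\tau^{-1/2}G_{2\tau}$, which gives
$$H_{G_\tau}(x,y)\le\frac{G_{2\tau}(x)+G_{2\tau}(y)}{\pi\rho\sqrt\tau}.$$
Since $\|G_{2\tau}*\mu\|_\infty\le\|G_\tau*\mu\|_\infty$, it follows that for every $z\in\mathbb R^2$ and $\mu\in\mathcal M_M$,
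$$\tfrac12\iint H^+_{G_\tau(\cdot-z)}\,d\mu\,d\mu\le\Big(\frac{m_\rho(\mu)}{8\pi\tau}+\frac M{\pi\rho\sqrt\tau}\Big)\|G_\tau*\mu\|_\infty .$$

Apply Lemma 5 to $\varphi_s=G_{\tau(s)}(\cdot-z)$, which solves $\partial_s\varphi_s+\Delta\varphi_s=0$. Integrate in time and take the supremum over $z$. The bounded, lower semicontinuous function $u(s)=\|G_{\tau(s)}*f_s\|_\infty$ then satisfies
$$u(s)\le u(r)+\int_r^s\beta u,$$
where $\beta$ is the integrand in the statement. Gronwall's lemma and $u(r)\le M/(4\pi\tau(r))$ finish the proof. ∎

**Proposition 7.** *Let $f$ be a relaxed solution on $[0,T]$. Suppose that $m_{\rho_0}(f_s)\le8\pi\alpha$ for all $s$, where $\rho_0>0$ and $0<\alpha<1$. Then*
$$\|f_t\|_\infty\le C(M,\alpha)/t\qquad\text{for }0<t\le\min(T,\rho_0^2).$$

*Proof.* Fix such a $t$. For $0<s\le t$, Lemma 6 on $[0,s]$ with $\rho=\rho_0$ and $b=8\pi\alpha$ gives
$$\|G_h*f_s\|_\infty\le\frac{Me^{2M/\pi}}{4\pi}(s+h)^{\alpha-1}h^{-\alpha}.$$
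Take $h=\ell^2$. Since $G_{\ell^2}\ge e^{-1/4}/(4\pi\ell^2)$ on $\bar B(0,\ell)$, we obtain
$$m_\ell(f_s)\le C(\ell^2/s)^{1-\alpha}\qquad(\ell>0). \tag{9}$$

Apply Lemma 6 again, now on $[t/2,t]$, with $h\le t/2$ and $\rho(s)=(t\tau(s))^{1/4}$. By (9) we may take $b(s)=C(\tau(s)/t)^{(1-\alpha)/2}$. The exponent is then at most
$$C\int_0^t\Big[(\tau/t)^{(1-\alpha)/2}+(\tau/t)^{1/4}\Big]\frac{d\tau}\tau ,$$
which is finite and depends only on $M$ and $\alpha$. Thus $\|G_h*f_t\|_\infty\le C(M,\alpha)/t$ uniformly in $h$. Let $h\to0$. ∎

**Corollary 8.** *Let $f$ be a relaxed solution on $[0,T)$, and let $\operatorname{at}(f_{t_0})<8\pi$. Then $(f_{t_0+t})_{t\ge0}$ is a mild solution for a short time. If $t_0>0$, then $\|f_t\|_\infty$ is bounded near $t_0$.*

*Proof.* By (7), there are $\alpha<1$ and $\rho_0>0$ with $m_{\rho_0}(f_s)\le8\pi\alpha$ for all $s$ near $t_0$. Proposition 7, started slightly before $t_0$, gives the last claim.

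For the first claim, shift time so that $t_0=0$. Proposition 7 gives $\|f_t\|_\infty\le C/t$ for small $t$. Hence $t^{1/4}\|f_t\|_{4/3}$ is bounded and $\||K|*f_t\|_\infty\le Ct^{-1/2}$. Therefore
$$\mathcal L^\pm(f_s,\varphi)=\langle f_s,\Delta\varphi+(K*f_s)\cdot\nabla\varphi\rangle\qquad\text{for small }s>0 .$$
Lemma 5 with $\varphi_s=G_{t-s}*\varphi$ and $\varphi\in C_c^\infty$ now gives (3). ∎

## 4. Atoms of mass at least $8\pi$

Throughout this section,
$$p(s)=\begin{cases}1,&0\le s\le1,\\ \cos^2\frac{\pi(s-1)}2,&1\le s\le2,\\0,&s\ge2,\end{cases}
\qquad q=-p',\qquad \varphi(x)=\int_{|x|^2}^\infty p(s)\,ds,\qquad\psi=\tfrac23\varphi .$$
Then $\varphi\in C_c^2$ and $0\le\psi\le1=\psi(0)$. We have
$$p_x-\psi(x)\ge\tfrac16|x|^2p_x,\qquad 1-\psi(x)\ge\tfrac23\min(|x|^2,1),\qquad \sup_{s'\ge s}q(s')\le\pi p(s)+q(s). \tag{10}$$
For the first two inequalities, note that $\psi=1-\frac23|x|^2$ for $|x|\le1$, and $\psi\le\frac23p_x$ for $|x|\ge1$. For the third, note that $q\le\pi/2$, that $p\ge1/2$ on $[0,3/2]$, and that $q$ is nonincreasing on $[3/2,\infty)$.

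Define
$$V(y)=-(1-p_y)\frac y{|y|^2},\qquad\omega(x)=|x|^2(p_x+q_x),\qquad\kappa(y)=\min(|y|^2,|y|^{-1}).$$
The field $V$ is Lipschitz, vanishes for $|y|\le1$, and satisfies $|V(y)|\le\min(1,1/|y|)$.

**Lemma 9.** *There is a universal constant $C_0$ such that, for $x\neq y$, the quantity*
$$S(x,y)=\pi H_\varphi(x,y)-p_xp_y-p_x\,x\cdot V(y)-p_y\,y\cdot V(x)$$
*satisfies $|S(x,y)|\le C_0[\omega(x)\kappa(y)+\omega(y)\kappa(x)]$.*

*Proof.* By symmetry assume $|x|\le|y|$. If $|y|\le1$ or $|x|\ge\sqrt2$, then $S=0$ by (8). So assume $|y|>1$ and $|x|<\sqrt2$. Then $\kappa(y)=1/|y|$.

*Case $|x|\le1/2$.* Here $p_x=1$ and $V(x)=0$, so (8) gives
$$S=(1-p_y)\,x\cdot\Big(\frac{x-y}{|x-y|^2}+\frac y{|y|^2}\Big).$$
The vector in brackets has norm $|x|/(|x-y||y|)\le2|x|/|y|^2$. Hence $|S|\le2\omega(x)\kappa(y)$.

*Case $|x|>1/2$.* It suffices to show that $|S|\le C(p_x+q_x)/|y|$. The three subtracted terms are bounded by $Cp_x/|y|$, because $p_y\le p_x$ and $p_y=0$ for $|y|\ge\sqrt2$. If $|y|\ge2$, the first form of (8) gives
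$$\pi|H_\varphi|\le p_x|x|/|x-y|\le Cp_x/|y| .$$
If $|y|\le2$, the second form of (8) and (10) give
$$\pi|H_\varphi|\le p_x+\tfrac12|x+y|^2\sup_{s\ge|x|^2}q(s)\le C(p_x+q_x).\qquad∎$$

**Proposition 10.** *There are a universal $\eta\in(0,1)$ and a constant $\Lambda=\Lambda(M)$ with the following property. Let $f$ be a relaxed solution on $[0,4R_0^2]$, and let $w_0=\langle f_0,\psi(\cdot/R_0)\rangle$. Suppose that*
$$w_0\ge8\pi\qquad\text{and}\qquad f_t\big(\bar B(0,\Lambda R_0)\big)\le w_0+\eta\quad\text{for all }t\le4R_0^2 .$$
*Then $w_0=8\pi$ and $\operatorname{at}(f_{4R_0^2})\ge8\pi$.*

*Proof.* Choose $\eta\in(0,1)$ with $4\eta C_0/\pi\le1/4$, and put $\Lambda=2M+2+M/\eta$.

*Step 1: a moving frame.* For $t<4R_0^2$ let $R(t)=(R_0^2-t/4)^{1/2}$, so that $R\dot R=-1/8$. Define $a(t)$ by
$$a(0)=0,\qquad \dot a=-\frac1{2\pi R}\int V\Big(\frac{x-a}R\Big)f_t(dx).$$
On compact subintervals of $[0,4R_0^2)$, the right side is bounded, continuous, and Lipschitz in $a$. So $a$ is well defined and $C^1$. Since $\int_0^{4R_0^2}dt/R=8R_0$, we have $|a|\le2MR_0$.

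Let $g_t$ be the image of $f_t$ under $x\mapsto z=(x-a(t))/R(t)$. Set
$$w=\langle g_t,\psi\rangle,\quad P=\langle g_t,p_z\rangle,\quad D=\langle g_t,|z|^2p_z\rangle,\quad Q=\langle g_t,|z|^2q_z\rangle,\quad k=\langle g_t,\kappa\rangle .$$

*Step 2: a differential inequality.* Let $\varphi_t(x)=\varphi(z)$. By scaling and Lemma 9,
$$R^2\mathcal L^-(f_t,\varphi_t)=\mathcal L^-(g_t,\varphi)\ge-4P+4Q+\frac{P^2}{2\pi}+\frac1\pi\langle g_t,zp_z\rangle\cdot\langle g_t,V\rangle-\frac{C_0}\pi k(D+Q).$$
Also $R^2\partial_t\varphi_t=2p_z\,z\cdot(R\dot a+R\dot R\,z)$, so
$$R^2\langle f_t,\partial_t\varphi_t\rangle=-\frac1\pi\langle g_t,zp_z\rangle\cdot\langle g_t,V\rangle-\frac D4 .$$
The terms containing $V$ cancel in the sum. By (10), $P\ge w+D/6$. Lemma 5 therefore gives, almost everywhere,
$$\tfrac32R^2w'\ge\frac P{2\pi}(w-8\pi)+\Big(\frac P{12\pi}-\frac14\Big)D+4Q-\frac{C_0}\pi k(D+Q). \tag{11}$$

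*Step 3: absorbing the errors.* Consider a time at which $w\ge w_0-\eta$. Then $P\ge w\ge6\pi$, so $P/(12\pi)-1/4\ge1/4$.

For $x$ outside $B=\bar B(0,\Lambda R_0)$ we have $|z|\ge2+M/\eta$. There $\psi(z)=0$ and $\kappa(z)\le\eta/M$. Inside $B$ we use $\kappa\le\frac32(1-\psi)$, which follows from (10). Hence
$$k\le\tfrac32\big(f_t(B)-w\big)+\eta\le4\eta .$$
By the choice of $\eta$, the last three terms of (11) have a nonnegative sum. Thus
$$w'\ge\frac{P}{3\pi R^2}(w-8\pi),\qquad 6\pi\le P\le M .$$

*Step 4: conclusion.* On any interval $[0,t]$ on which $w\ge w_0-\eta$, we integrate this inequality and use $w_0\ge8\pi$:
$$w(t)-8\pi\ge(w_0-8\pi)\exp\int_0^t\frac{2\,ds}{R(s)^2}=(w_0-8\pi)\Big(\frac{R_0}{R(t)}\Big)^{16}. \tag{12}$$
In particular $w(t)\ge w_0$. By continuity, (12) holds for all $t<4R_0^2$.

Since $w\le M$ and $R(t)\to0$, we must have $w_0=8\pi$. Moreover $m_{2R(t)}(f_t)\ge w(t)\ge8\pi$, so (7) gives $\operatorname{at}(f_{4R_0^2})\ge8\pi$. ∎

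**Corollary 11.** *Let $f$ be a relaxed solution on $[0,T)$, $T>0$, with $f_0(\{x_0\})\ge8\pi$. Then $f_0(\{x_0\})=8\pi$, the point $x_0$ is isolated in the support of $f_0$, and $\operatorname{at}(f_t)\ge8\pi$ for all small $t$.*

*Proof.* Assume $x_0=0$ and put $m=f_0(\{0\})$. Choose $\rho>0$ with $f_0(\bar B(0,\rho))<m+\eta$. By the portmanteau theorem, $f_t(\bar B(0,\rho))\le m+\eta$ for small $t$.

Since $w_0\ge m$, Proposition 10 applies for every small $R_0$. It gives $\operatorname{at}(f_{4R_0^2})\ge8\pi$ and $w_0=8\pi$. The latter forces $m=8\pi$ and $f_0(B(0,R_0)\setminus\{0\})=0$. ∎

## 5. Proof of Theorem 1

**Part (a).** By Lemma 4, a weak solution is relaxed and has no atoms for almost every time. If $\operatorname{at}(f_0)\ge8\pi$, this contradicts Corollary 11.

From now on $\operatorname{at}(f_0)<8\pi$. We shall prove the following statement, which by Lemma 4 contains the uniqueness and maximality in (b):

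> **(U)** Every relaxed solution on an interval $I$ starting from $f_0$ satisfies $\sup I\le T^*$ and coincides with $f$.

**Step 1: uniqueness while the atoms are small.** Let $f$ and $\tilde f$ be relaxed solutions on $[0,T]$ starting from $f_0$. Suppose $\operatorname{at}(f_t)<8\pi$ for all $t<T$. Let $t_0$ be the largest time such that they agree on $[0,t_0]$.

If $t_0<T$, Corollary 8 shows that both are, for a short time after $t_0$, mild solutions starting from $f_{t_0}$. By Theorem BM they agree beyond $t_0$, a contradiction. So they agree on $[0,T]$.

**Step 2: the maximal solution.** Let $T^*$ be the supremum of those $T$ for which some weak solution on $[0,T)$ starts from $f_0$ and has $\operatorname{at}(f_t)<8\pi$ for all $t$. Theorem BM gives $T^*>0$. By Step 1, these solutions are restrictions of a single solution $f$ on $[0,T^*)$.

By Corollary 8 and its proof, $t\|f_t\|_\infty$ is bounded on $(0,T]$ for each $T<T^*$, and $f$ is mild on $[0,T]$. So $f$ is smooth and positive for $0<t<T^*$.

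Suppose $T^*<\infty$. Estimate (6) shows that $f_t$ converges vaguely as $t\uparrow T^*$. Applied to cutoffs $\chi(\cdot/j)$, it also shows that $(f_t)_{t<T^*}$ is tight. Thus $f$ extends to a weak solution on $[0,T^*]$. We have $\operatorname{at}(f_{T^*})\ge8\pi$, since otherwise Theorem BM would extend $f$ further, contradicting the definition of $T^*$.

**Step 3: if $T^*<\infty$, then $f_{T^*}$ has full support.** Suppose not. After a translation and a scaling, $f_{T^*}(\bar B(0,2))=0$. Then $f_t(\bar B(0,2))\le4$ on some interval $[t_1,T^*]$ with $0<t_1<T^*$.

Take $\varphi=v^3$, where $v_x=(1-|x|^2)_+$. Then $p_x=3v_x^2$, $|\nabla\varphi|\le6v^2$ and $\Delta\varphi=24v-36v^2$.

If $0<|x-y|\le1$, then either $H_\varphi(x,y)=0$ or $|x+y|\le3$. Moreover $|p_x-p_y|\le3(v_x+v_y)\big||x|^2-|y|^2\big|$. So (8) gives
$$H_\varphi(x,y)\ge-\tfrac{27}{2\pi}(v_x+v_y)\ge-5(v_x+v_y).$$
If $|x-y|>1$, then $|H_\varphi(x,y)|\le v_x^2+v_y^2$. Hence, on $[t_1,T^*]$,
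$$\mathcal L^-(f_t,\varphi)\ge\big\langle f_t,\,(24-20)v-(36+M)v^2\big\rangle\ge-\frac{(36+M)^2}{16}\langle f_t,\varphi\rangle .$$
Since $\langle f_{t_1},\varphi\rangle>0$, Gronwall's lemma gives $\langle f_{T^*},\varphi\rangle>0$, a contradiction.

**Step 4: proof of (U).** By Step 1, a relaxed solution starting from $f_0$ agrees with $f$ at all times $t\le T^*$ in $I$. Suppose it were defined beyond $T^*$. Corollary 11, applied at time $T^*$, would give an isolated point in the support of $f_{T^*}$. This contradicts Step 3. So (U) and (b) are proved.

**Step 5: proof of (c).** If $T^*<\infty$, then $f_{T^*}$ has full support and an atom of mass at least $8\pi$. Hence $M>8\pi$.

Conversely, let $M>8\pi$. For large $R_0$ we have $w_0>\max(8\pi,M-\eta)$. Proposition 10 then excludes a solution on $[0,4R_0^2]$, so $T^*<\infty$.

**Step 6: proof of (d).** Apply Proposition 7 with $\alpha=M/8\pi$ and $\rho_0$ arbitrarily large. This gives $\|f_t\|_\infty\le C_M/t$ for all $t>0$. Splitting the integral at $|x-y|=\sqrt t$ gives
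$$\int|x-y|^{\gamma-2}f_t(dy)\le\Big(\frac{2\pi C_M}\gamma+M\Big)t^{\gamma/2-1},$$
and (2) follows. ∎

For optimality, take $f_0=M\delta_0$. Uniqueness and scaling give $f_t(x)=t^{-1}f_1(x/\sqrt t)$, so the powers of $t$ in (2) are exact. For $\gamma\le0$ the double integral is infinite, because $f_t$ is continuous and positive.

## 6. Proofs of Theorems 2 and 3

Both theorems follow from one deterministic lemma.

**Lemma 12.** *Let $f_0\in\mathcal M_M$ with $\operatorname{at}(f_0)<8\pi$, and let $0<T<\infty$. Let $\mu^n\in C([0,T];\mathcal M_{M_n})$ and $\tau_n\in[0,T]$ satisfy the following.*

*(i) $\mu^n_0\to f_0$ weakly.*

*(ii) $\mu^n$ is constant on $[\tau_n,T]$, and $\operatorname{at}(\mu^n_{\tau_n})\ge8\pi$ if $\tau_n<T$.*

*(iii) For each $\varphi\in C_c^\infty$,*
$$\varepsilon_n(\varphi):=\sup_{0\le s\le t\le\tau_n}\Big[\langle\mu_t^n-\mu^n_s,\varphi\rangle-\int_s^t\mathcal L^+(\mu_u^n,\varphi)\,du\Big]\to0 .$$

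*Then $\tau_n\to T\wedge T^*$ and $\sup_{t\le T}d(\mu^n_t,f_{t\wedge T^*})\to0$.*

*Proof.* We have $M_n\to M$. For all $s,t\le T$,
$$|\langle\mu^n_t-\mu_s^n,\varphi\rangle|\le C\|\nabla^2\varphi\|_\infty|t-s|+\varepsilon_n(\varphi)+\varepsilon_n(-\varphi). \tag{13}$$
Let $\chi_j=\chi(\cdot/j)$, where $\chi\in C_c^\infty$, $0\le\chi\le1$, and $\chi=1$ near $0$. Then (13) gives
$$\limsup_n\,\sup_{t\le T}\langle\mu_t^n,1-\chi_j\rangle\le\langle f_0,1-\chi_j\rangle+CTj^{-2}.$$
Each single curve has compact range, so the whole family $\{\mu^n_t\}$ is tight. By (13), the continuous functions $t\mapsto\langle\mu^n_t,\varphi\rangle$ are equicontinuous. By the Arzelà–Ascoli theorem, every subsequence has a further subsequence along which $\mu^n\to\mu$ uniformly and $\tau_n\to\tau$.

The limit starts from $f_0$ and is constant on $[\tau,T]$. Upper semicontinuity of $\mathcal L^+$ and Fatou's lemma give (5) for $s\le t<\tau$, and continuity extends it to $t=\tau$. So $\mu$ is a relaxed solution on $[0,\tau]$. By (U), $\tau\le T^*$ and $\mu=f$ on $[0,\tau]$.

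If $\tau<T$, then (ii) and (7) give $\operatorname{at}(f_\tau)\ge8\pi$, so $\tau=T^*$. Hence in all cases $\tau=T\wedge T^*$ and $\mu_t=f_{t\wedge T^*}$. The limit does not depend on the subsequence, which proves the lemma. ∎

**Proof of Theorem 2.** By (7), $\operatorname{at}(f_0^n)<8\pi$ for large $n$. For each $T$, apply Lemma 12 with $\mu_t^n=f^n_{t\wedge T_n^*}$ and $\tau_n=T\wedge T^*_n$. Here $\varepsilon_n=0$. ∎

**Proof of Theorem 3.** Fix $T<\infty$ and $\varphi\in C_c^\infty$, and let $F(x)=\frac MN\sum_i\varphi(x^i)$. Then
$$A_NF(X_t)=\mathcal L(\mu_t^N,\varphi),\qquad A_N(F^2)-2FA_NF=2|\nabla F|^2\le\frac{2M^2}N\|\nabla\varphi\|_\infty^2 .$$
Put
$$Z_t=\langle\mu^N_{t\wedge\zeta_N}-\mu^N_0,\varphi\rangle-\int_0^{t\wedge\zeta_N}\mathcal L(\mu_s^N,\varphi)\,ds .$$

Exhaust $E_N$ by an increasing sequence of relatively compact, permutation-invariant open sets. Their exit times $\sigma_k$ increase to $\zeta_N$. Apply (P2) to $F$ and $F^2$, multiplied by a permutation-invariant cutoff equal to $1$ near the closure of the $k$-th set. This shows that $Z_{\cdot\wedge\sigma_k}$ is a martingale with bracket $2\int_0^{\cdot\wedge\sigma_k}|\nabla F(X_s)|^2ds$. By Doob's inequality and continuity of $Z$,
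$$\mathbb E\sup_{t\le T}Z_t^2\le\frac{8M^2T}N\|\nabla\varphi\|_\infty^2 .$$

By (P1), for almost every $t<\zeta_N$ the diagonal has $\mu_t^N\otimes\mu_t^N$-measure $M^2/N$. With $\tau_N=T\wedge\zeta_N$, we therefore have
$$\varepsilon_N(\varphi)\le2\sup_{t\le T}|Z_t|+\frac{M^2T}{4\pi N}\|\nabla^2\varphi\|_\infty\longrightarrow0\quad\text{in probability}.$$

Realise all the systems on one probability space, and fix a countable $C^2$-dense subset of $C_c^\infty$. Every subsequence has a further subsequence along which, almost surely, $\mu_0^N\to f_0$ and $\varepsilon_N(\varphi)\to0$ for all $\varphi$ in this subset. By (4), $\varepsilon_N$ is Lipschitz for the $C^2$ norm, uniformly in $N$. So (iii) holds almost surely along this subsequence.

Condition (ii) holds because $X_{\zeta_N}\notin E_N$ when $\zeta_N<\infty$. Lemma 12 now gives almost sure convergence along the subsequence. Hence the full sequence converges in probability. Since $T$ is arbitrary, the theorem follows. ∎

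## 7. The known particle systems satisfy (P1) and (P2)

For $M<8\pi$ and large $N$, the solutions of [FJ] solve the stochastic equation with $\int_0^T|X_t^i-X_t^j|^{-1}dt<\infty$ for $i\ne j$. This gives (P1), and Itô's formula gives (P2).

For general $M$, put $\theta=M/4\pi$. The main theorem of [T2] assumes
$$N>3\theta\qquad\text{and}\qquad 2N/\theta\notin\Big\{n-\tfrac{n-4}{2n-5}:n\ge4\Big\}.$$
This excludes only finitely many $N$. Indeed, a failure of the second condition forces $\theta$ to be rational. Then $2N/\theta$ takes finitely many values modulo $1$, whereas the fractions $\frac{n-4}{2n-5}\in[0,\frac12)$ are all distinct.

After the time change $t\mapsto2t$, that theorem provides, for every initial law on $E_N$, a continuous Markov process killed on leaving $E_N$, with the following properties.

- It satisfies (P1) and has a left limit in $(\mathbb R^2)^N$ at a finite killing time. We stop it at this limit.
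- Its semigroup $\mathsf P_t$ is Feller on $C_0(E_N)$.
- Its Dirichlet form is the closure of $\int\nabla u\cdot\nabla v\,W\,dx$ on $C_c^\infty(E_N)\subset L^2(W\,dx)$. Here $W=\prod_{i<j}|x^i-x^j|^{-M/(2\pi N)}$ is locally integrable on $E_N$.

We deduce (P2). Let $\Psi\in C_c^\infty(E_N)$ be permutation-invariant. Then $\nabla_i\Psi-\nabla_j\Psi$ vanishes on $\{x^i=x^j\}$, so it is $O(|x^i-x^j|)$. Hence $A_N\Psi$ is bounded, compactly supported, and continuous away from collisions.

Replace $|x^i-x^j|^2$ by $|x^i-x^j|^2+\epsilon$ in $W$, integrate by parts, and let $\epsilon\to0$ by dominated convergence. This gives
$$\int\nabla\Psi\cdot\nabla v\,W\,dx=-\int v\,A_N\Psi\,W\,dx\qquad(v\in C_c^\infty(E_N)).$$
So $\Psi$ lies in the domain of the $L^2$ generator, and
$$\mathsf P_t\Psi-\Psi=\int_0^t\mathsf P_sA_N\Psi\,ds\quad\text{almost everywhere on }E_N .$$

Both sides are continuous. For the right side, the measures $\int_0^t\mathsf P_s(x,\cdot)\,ds$ depend vaguely continuously on $x$ by the Feller property, and they do not charge collisions by (P1). The identity therefore holds everywhere, and the Markov property gives (P2).

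## References

- **[BJW]** D. Bresch, P.-E. Jabin, Z. Wang, *Mean-field limit and quantitative estimates with singular attractive kernels*, arXiv:2011.08022.
- **[BM]** J. Bedrossian, N. Masmoudi, *Existence, uniqueness and Lipschitz dependence for Patlak–Keller–Segel and Navier–Stokes in $\mathbb R^2$ with measure-valued initial data*, Arch. Ration. Mech. Anal. 214 (2014), 717–801; arXiv:1205.1551.
- **[BZ]** P. Biler, J. Zienkiewicz, *Existence of solutions for the Keller–Segel model of chemotaxis with measures as initial data*, arXiv:1507.00497.
- **[CLW]** H. Chen, J.-M. Li, K. Wang, *Blow up analysis for Keller–Segel system*, arXiv:2210.12299.
- **[CRS]** A. Chodron de Courcel, M. Rosenzweig, S. Serfaty, *The attractive log gas: stability, uniqueness, and propagation of chaos*, arXiv:2311.14560.
- **[DS]** J. Dolbeault, C. Schmeiser, *The two-dimensional Keller–Segel model after blow-up*, Discrete Contin. Dyn. Syst. 25 (2009).
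- **[EM]** G. Egaña Fernández, S. Mischler, *Uniqueness and long time asymptotic for the Keller–Segel equation: the parabolic–elliptic case*, Arch. Ration. Mech. Anal. 220 (2016).
- **[FJ]** N. Fournier, B. Jourdain, *Stochastic particle approximation of the Keller–Segel equation and two-dimensional generalization of Bessel processes*, arXiv:1507.01087.
- **[FT]** N. Fournier, Y. Tardy, *A simple proof of non-explosion for measure solutions of the Keller–Segel equation*, arXiv:2202.03508.
- **[FT2]** N. Fournier, Y. Tardy, *Collisions of the supercritical Keller–Segel particle system*, J. Eur. Math. Soc.
- **[LSV]** S. Luckhaus, Y. Sugiyama, J. J. L. Velázquez, *Measure valued solutions of the 2D Keller–Segel system*, arXiv:1011.0282.
- **[ORT]** C. Olivera, A. Richard, M. Tomašević, *Quantitative approximation of the Burgers and Keller–Segel equations by moderately interacting particles*, arXiv:2004.03177; see also the account of their work in [T1].
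- **[P]** F. Poupaud, *Diagonal defect measures, adhesion dynamics and Euler equation*, Methods Appl. Anal. 9 (2002).
- **[SS]** T. Senba, T. Suzuki, *Weak solutions to a parabolic-elliptic system of chemotaxis*, J. Funct. Anal. 191 (2002).
- **[T1]** Y. Tardy, *Weak convergence of the empirical measure for the Keller–Segel model in both subcritical and critical cases*, arXiv:2205.04968.
- **[T2]** Y. Tardy, *Existence, uniqueness, Feller property and Dirichlet form of the Keller–Segel particle system up to blow up*, arXiv:2611.08207.
- **[W]** D. Wei, *Global well-posedness and blow-up for the 2-D Patlak–Keller–Segel equation*, J. Funct. Anal. 274 (2018).
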